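\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\BGm}{B\mathbb{G}_m}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}

\title{Nonruled divisors and double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be any smooth projective variety and $H$ an ample divisor on $V$ such that $|H|$ is free. We show that no smooth divisor $X\in|dH|$ of dimension at least $3$ is ruled if $d\geqslant 9$. In odd dimension the same holds for $d\geqslant 3$, for double covers of $V$ branched over a smooth divisor in $|2rH|$ with $r\geqslant 2$, and for all smooth deformations of smoothings of ordinary triple points.
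\end{abstract}

\maketitle

\section{Introduction.}
\label{section:introduction}

Let $V$ be a smooth projective variety\footnote{We work over $\mathbb{C}$. A variety is ruled if it is birational to $B\times\PP^1$ for some variety $B$. Deformation equivalence refers to smooth projective families.} and $H$ an ample divisor on $V$ such that $|H|$ has no base points. Let $X$ be either a smooth divisor in $|dH|$ or the double cover $w^2=f$ of $V$, where $f$ is a section of $2rH$ with smooth zero locus. When is $X$ nonrational?

If $V$ is a hypersurface, the following result is due to \cite{Ch06}.

\begin{theorem}
\label{theorem:Cheltsov}
A smooth double cover of a smooth cubic or quartic hypersurface is birationally superrigid if it is a Fano variety of index $1$ and dimension at least $7$.
\end{theorem}

The assumption on the index is essential for this conclusion, and the proof uses the geometry of $V$. We show that nonrationality requires neither.

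\begin{theorem}
\label{theorem:main}
Let $X\in|dH|$ be a smooth divisor of dimension $n\geqslant 3$. Suppose that either $d\geqslant 9$, or $n$ is odd and $d\geqslant 3$. Then $X$ is not ruled. In particular, it is nonrational.
\end{theorem}

\begin{theorem}
\label{theorem:double}
Suppose that $\dim(V)\geqslant 3$ is odd and $r\geqslant 2$. Then the double cover of $V$ branched over any smooth divisor in $|2rH|$ is not ruled.
\end{theorem}

\begin{example}
The double cover of $\mathrm{Gr}(3,8)$ branched over any smooth quartic section is a nonrational Fano variety of dimension $15$ and index $6$. Any smooth section of $\mathrm{Gr}(5,100)$ by a hypersurface of degree $9$ is a nonrational Fano variety of dimension $474$ and index $91$.
\end{example}

The odd-dimensional part of Theorem~\ref{theorem:main} is a case of the following criterion, which involves no ambient variety.

\begin{theorem}
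\label{theorem:smoothing}
Let $\mathcal{X}\to\Delta$ be a projective morphism with connected fibers from a smooth variety onto a smooth curve. Suppose that some fiber is singular, has odd dimension $n\geqslant 3$, and all its singular points are ordinary points of the same multiplicity $e\geqslant 3$. Then no variety deformation equivalent to a smooth fiber is ruled.
\end{theorem}

For large $d$ one can exclude more than rulings.

\begin{theorem}
\label{theorem:fibrations}
For every $k$ there is a number $d(k)$, independent of $V$, $H$ and $n$, such that no smooth divisor $X\in|dH|$ of dimension $n\geqslant 3$ with $d\geqslant d(k)$ is birational to a fibration whose general fiber is uniruled of dimension at most $k$.
\end{theorem}

For \emph{every} smooth member of a family, nonrationality is known for cubic threefolds by \cite{CG72}, and for many Fano varieties of index $1$ by birational rigidity (see \cite{Ch06}, \cite{dF13}, \cite{Zh20}). General hypersurfaces of index $2$ are treated in \cite{Pu16}. Whether every smooth hypersurface of degree at least $4$ is nonrational is asked in \cite{Ko19}. Much more is known about \emph{very general} members. Reduction to positive characteristic proves nonruledness when the degree is comparable to the dimension (see \S V in \cite{Ko96}, and \cite{Fi26}). Very general hypersurfaces of degree at least $4$ are not stably rational by \cite{Sch19}, \cite{Ho26}, \cite{BBPZ26} and the work they build on, and a very general cubic fourfold is nonrational by \cite{KKPY25}.

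There are rational smooth cubics in every even dimension, and stably rational ones in every dimension at least $3$ (see \cite{TZ26}). So for $d=3$ one can neither drop the parity condition nor conclude stable nonrationality. Our results leave open even-dimensional divisors with $4\leqslant d\leqslant 8$ and even-dimensional double covers.

The obstruction we use says, roughly, that all counts of rational curves through a point are divisible by a prime $p$. Rational Gromov--Witten invariants have denominators, so we count in Morava $E$-theory, following \cite{AB21} and \cite{AMS24}; another integral theory is constructed in \cite{BX22}. The obstruction is invariant under deformations, and it passes from a component of a suitable degeneration to the smooth fibers (Section~\ref{section:null}). It is also birationally invariant (Section~\ref{section:birational}). The model for this part is the birational invariance of symplectic uniruledness in \cite{HLR08}, which builds on \cite{MP06}. We find the obstruction on some weighted hypersurfaces in Section~\ref{section:vanishing}, and reduce all four theorems to these in Section~\ref{section:nonruledness}.

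\section{Preliminaries.}
\label{section:preliminaries}

Fix a prime $p$ and a natural number $h$. Let $E$ be Morava $E$-theory of height $h$ over $\overline{\mathbb{F}}_p$. It is $2$-periodic, $E^1(\mathrm{pt})=0$, and $E^0(\mathrm{pt})$ is a complete regular local ring with residue field $\overline{\mathbb{F}}_p$. Let $K$ be the quotient of $E$ by the maximal ideal, which is an associative $E$-algebra. The cohomology of a stack means that of the homotopy type of its complex points. We call a class in $E^0$ \emph{negligible} if its image in $K^0$ is zero.

We choose a periodic complex orientation of $E$ that commutes with power operations (see \cite{An95}, \cite{Zhu20}), and put all Chern classes in degree $0$. The Euler class of a bundle $F$ is denoted by $\mathrm{e}(F)$. We use three standard facts:
\begin{itemize}
\item for a line bundle $M$, the class $c_1(M^{p})$ is a unit times $c_1(M)^{p^h}$ in $K^0$;
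\item a separated Deligne--Mumford stack whose stabilizers have order prime to $p$ has the same $E$-cohomology as its coarse space;
\item if $G$ is a product of symmetric groups, then $E^1(BG)=0$ and $E^0(BG)$ is free of finite rank (see \cite{St98}), so that
\end{itemize}
\begin{equation}
\label{equation:Kunneth}
E^0(T\times BG)=E^0(T)\otimes E^0(BG)\quad\text{for every stack } T.
\end{equation}

Let a finite group $G$ act on a finite set $I$ and compatibly on stacks $T_i$, $i\in I$. An equivariant class $\alpha=(\alpha_i)\in E^0([\coprod T_i/G])$ has a \emph{norm}, or equivariant external product,
$$
\Nm(\alpha)\in E^0\big([\textstyle\prod T_i/G]\big),
$$
given by power operations. The norm is multiplicative. It is also distributive: if $\alpha=\sum_k\alpha^{k}$, then $\Nm(\alpha)$ is the sum, over the orbits of functions $i\mapsto k(i)$, of the transfers of $\Nm(\alpha_i^{k(i)})$ from their stabilizers.

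We use virtual classes in the following form.

\begin{theorem}
\label{theorem:Gysin}
Let $f:M\to S$ be a proper quasi-smooth morphism of derived Artin stacks with finite relative stabilizers. There is a push-forward $f_*$ in $E$-cohomology, also with supports and over analytic open subsets of $S$, with the following properties:
\begin{itemize}
\item it is induced by a map of $E$-modules, so it acts on $K$-cohomology and preserves negligible classes;
\item it is compatible with composition and derived base change, and satisfies the projection formula;
\item it is the usual Gysin map for manifolds, and $f_*(1)=\mathrm{e}(F)$ if $M$ is the derived zero locus of a section of a bundle $F$;
\item for an equivariant family of such morphisms $f_i$ one has $(\prod f_i)_*\Nm(\alpha_i)=\Nm(f_{i*}\alpha_i)$.
\end{itemize}
\end{theorem}

This is the construction of \S 3 in \cite{Kh19}, applied to sheaves of $K$-local $E$-modules in the complex topology. Deformation to the normal bundle and the Thom isomorphism give a map $E_M\to f^!E_S$, hence a map $f_!E_M\to E_S$. One then needs the natural map $f_!\to f_*$ to be invertible, which is the reason for the usual restriction to rational coefficients. This reduces on stalks to the invertibility of the map from homotopy orbits to homotopy fixed points of a finite group, which holds $K$-locally by \cite{HS96}. The same substitution is made in \cite{AB21} and \cite{AMS24}. Each step commutes with external products and permutations of factors; for the Thom isomorphism this is our choice of orientation. That gives the last property.

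A \emph{pair} $(Y,D)$ consists of a smooth proper Deligne--Mumford stack $Y$ with projective coarse space and a smooth divisor $D$, possibly empty, such that $Y\setminus D$ is a scheme. A \emph{simple degeneration} is a flat proper morphism $W\to\Delta$ from a smooth Deligne--Mumford stack to a smooth pointed curve, with coarse space projective over $\Delta$, such that $W_t$ is a smooth variety for $t\ne 0$ and $W_0=Y+P$, where $Y$ and $P$ are smooth and meet transversally along $D$. Neither $Y$ nor $D$ needs to be connected.

We use the expansions of \cite{Li02} in the twisted form of \cite{AF16}. Let $\cT$, $\cT^\sim$ and $\cT_\Delta$ be the smooth Artin stacks of expanded pairs, of rubber chains, and of expanded degenerations (see \cite{ACFW13}). Choosing one singular divisor of an expansion gives the normalizations
$$
\nu:\cT\times\cT^\sim\to\cT,\qquad \nu_0:\cT\times\cT\to\cT_\Delta
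$$
of the boundary and of the central fiber.

\begin{lemma}
\label{lemma:expansions}
The $E$-homology of $\cT$ and of $\cT^\sim$ is free on even classes. The module $E^0(\cT)$ has a topological basis consisting of $1$ and of classes in the image of $\nu_*$. The class with supports of the central fiber of $\cT_\Delta$ equals $\nu_{0*}(\theta)$ for some $\theta$ that restricts to $1$ on the open point.
\end{lemma}

\begin{proof}
Stratify by the number of singular divisors. Each stratum is of the form $\BGm^k$ and has only even cohomology, so all Gysin sequences are short exact. Each boundary stratum is the open point of a product of copies of $\cT$ and $\cT^\sim$ that maps properly through $\nu$ or $\nu_0$. Its cohomology is generated by Chern classes of line bundles that extend to this product. The assertions follow.
\end{proof}

Bound the degree of curves, and choose a sufficiently divisible number $\rho$. Replace $Y$ by its $\rho$-th root stack along $D$. For a degeneration, take $\rho$-th roots of $Y$, of $P$ and of the parameter on $\Delta$. By a \emph{map} we mean a stable representable map from a connected twisted curve of genus $0$ to an expansion of this target, transversal to the singular divisors and to the boundary. Its marked points are called \emph{legs}. We need the following facts from \cite{AF16}.

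Maps with given discrete data form a Deligne--Mumford stack that is proper, or proper over $\Delta$. It is quasi-smooth over $\cT$, $\cT^\sim$ or $\cT_\Delta$. Its derived structure is that of the space of lifts of a map to the universal expansion of $[\mathbb{A}^1/\mathbb{G}_m]$, or of the universal node, and has tangent complex $R\Gamma$ of the logarithmic tangent bundle.

The \emph{contact legs} are the points over the boundary. Each of them evaluates in a \emph{sector}, that is, a part of the rigidified inertia stack of the root gerbe of $D$. If $Y$ is a variety, the sector for contact order $\mu$ is the gerbe $D_\mu$ of $\mu$-th roots of the normal bundle of $D$. The other legs are untwisted and are called \emph{interior}. They evaluate in $Y\times\BGm$ or $W\times\BGm$, where the second factor records the cotangent line. Cutting along a chosen singular divisor identifies maps with collections of maps to its two sides, matched in the sectors.

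\section{Null varieties.}
\label{section:null}

Let $(Y,D)$ be a pair and $O\in Y\setminus D$. A \emph{type} $\sigma$ consists of a nonzero class $\beta\in H_2(Y,\mathbb{Q})$ and a finite set of legs $J$ containing a distinguished leg $1$, where each leg is declared to be interior or is assigned a sector. Let $T_j$ be the evaluation stack of the leg $j$. Let $M_\sigma$ be the derived stack of maps of this type with one more interior leg $0$, which is required to map to $O$.

An \emph{insertion} consists of a partition of $J$ into colors, one of which is $\{1\}$, and of classes $\alpha_j\in E^0(T_j)$, where $T_j$ and $\alpha_j$ depend only on the color of $j$. If the leg $1$ is interior, we require $\alpha_1$ to vanish on $O\times\BGm$. Let $G$ be the group of permutations preserving colors. For $b\in E^0(\cT)$ put
$$
\langle b;\alpha\rangle_\sigma=\big([M_\sigma/G]\to BG\big)_*\big(b\cdot\ev^*\Nm(\alpha)\big)\in E^0(BG).
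$$
We say that the type $\sigma$ is null if all these classes are negligible.

\begin{definition}
\label{definition:null}
The pair $(Y,D)$ is \emph{$p$-null} if, for every bound on the degree, all types within this bound are null for all sufficiently large $h$ and sufficiently divisible $\rho$. A smooth projective variety $X$ is $p$-null if $(X,\varnothing)$ is.
\end{definition}

By base change this depends only on the connected component containing $O$, and a variety deformation equivalent to a $p$-null one is $p$-null.

\begin{remark}
\label{remark:twisted}
Suppose that $\sigma$ is null. Let any finite group $G'$ act on its legs, fixing $1$ and preserving the $T_j$. Take an equivariant family of classes $\alpha_j\in E^0(T_j)\otimes E^0(BG'_j)$, where the first factors of $\alpha_1$ vanish on $O\times\BGm$ if the leg $1$ is interior. Then the push-forward of $b\cdot\ev^*\Nm(\alpha)$ to $BG'$ is negligible. Indeed, by distributivity it is a sum of transfers of multiples of pull-backs of classes $\langle b;\alpha'\rangle_\sigma$.
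\end{remark}

\begin{lemma}
\label{lemma:fibration}
Let $g:X\to B$ be a morphism of smooth projective varieties with uniruled general fiber $F$, and $A$ a line bundle on $X$ that is ample on $F$. Then $X$ is not $p$-null in each of the following cases:
\begin{itemize}
\item $F\cong\PP^1$ and $A$ has degree $1$ on $F$;
\item $(F,A|_F)$ lies in a given bounded family, and $p$ exceeds a constant depending only on that family.
\end{itemize}
\end{lemma}

\begin{proof}
Let $O\in F$ be very general, and $\beta$ the class of a rational curve in $F$ through $O$ of minimal $A$-degree. Take $J=\{1\}$. Any map of class $\beta$ through $O$ lies in $F$, and has one nonconstant component, which is free and birational onto its image. So $M_\sigma$ is a smooth projective scheme of the expected dimension $s$, namely the universal family of these curves. By bend and break $\ev_1$ is generically finite on each component. Thus the invariant with $\alpha_1=c_1(A)^s$ is a positive integer. It equals $1$ in the first case and is bounded in the second.
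\end{proof}

Now we describe how a curve splits. Let $M$ be a stack of maps to a pair or to a simple degeneration. Suppose that it has a leg called the \emph{root}, which is usually the leg $0$, and that its other legs $j\in J$ carry classes $\alpha_j$, with group $G$ as above. Let $\mathcal{B}$ be the derived pull-back of $M$ along $\nu$ or $\nu_0$.

A point of $\mathcal{B}$ is a map with a chosen singular divisor, which cuts the curve into a tree of connected \emph{pieces}. The piece containing the root is the \emph{core}. The connected components of the rest of the curve are the \emph{branches}. As the genus is zero, each branch is attached to the core at exactly one contact leg.

Stabilize each branch separately, by contracting the components of the target over which it consists of trivial cylinders. Branches with a given class, a given set of legs $A\subset J$ and a given attaching sector $T$ form a proper quasi-smooth stack $N$. It maps to the stack $\mathcal{S}_N$ of its targets, which is a product of copies of $\cT$ and $\cT^\sim$. If the whole branch is a trivial cylinder, then $N=T$ and $\mathcal{S}_N$ is a point. Let $G_A$ be the group of permutations of $A$ preserving colors. For $b\in E^0(\mathcal{S}_N)$ put
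$$
t_N(b)=\ev_*\big(b\cdot\Nm(\alpha|_A)\big)\in E^0(T\times BG_A).
$$

\begin{lemma}
\label{lemma:cutting}
Let $\vartheta$ be a class on $\cT\times\cT^\sim$ or $\cT\times\cT$ respectively. The push-forward of $\vartheta\cdot\Nm(\alpha)$ from $[\mathcal{B}/G]$ to $BG$ is a convergent sum of push-forwards of classes
\begin{equation}
\label{equation:term}
\gamma\cdot b_0\cdot\Nm(\alpha|_{\mathrm{core}})\cdot\Nm\big(t_{N_i}(b_i)\big)\in E^0([R/G']).
\end{equation}
Here $R$ is a stack of cores, the $N_i$ are the stacks of the attached branches, $G'$ is a group of symmetries of these data, $\gamma\in E^0(BG')$, and $b_0$, $b_i$ are basis classes on the stacks of targets. If the root is a contact leg with sector $T$, the same holds for the push-forward to $T\times BG$.
\end{lemma}

\begin{proof}
Fix the discrete data of the core and the branches, and let $G''$ be their group of symmetries. Let $\mathcal{S}$ parametrize targets with a chosen singular divisor, together with partial contractions to a target in $\mathcal{S}_R$ and to a target in each $\mathcal{S}_{N_i}$, such that no rubber component is contracted by all of them. This is a smooth stack, and
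$$
\kappa:\mathcal{S}\to\mathcal{S}_R\times\textstyle\prod\mathcal{S}_{N_i}
$$
is proper. A transversal map is recovered from its stabilization by base change along the contraction of the target, and this does not change $R\Gamma$ of the logarithmic tangent bundle. Hence our part of $[\mathcal{B}/G]$ is the quotient by $G''$ of the derived pull-back of $R\times_{\prod T_i}\prod N_i$ along $\kappa$, as in the treatment of disconnected curves in \cite{AF16}. So we may work on $R\times_{\prod T_i}\prod N_i$, with $\vartheta$ replaced by $\kappa_*\vartheta$.

By Lemma~\ref{lemma:expansions} the $E$-homology spectrum of $\mathcal{S}_R\times\prod\mathcal{S}_{N_i}$ is a permutation module over $G''$, with a basis of products of even basis classes. Therefore $\kappa_*\vartheta$ is a sum of transfers of classes $\gamma\cdot b_0\cdot\Nm(b_i)$ from subgroups $G'\subset G''$. On a proper Deligne--Mumford stack this sum converges, because the $K$-homology of such a stack is finite-dimensional. It remains to push forward along $\prod N_i\to\prod T_i$, using the last property in Theorem~\ref{theorem:Gysin}.
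\end{proof}

Suppose that the root is the leg $0$, which maps to $O\in Y\setminus D$. Then $R=M_{\sigma'}$ for a type $\sigma'$ of the pair $(Y,D)$. Its distinguished leg is the leg $1$ if that lies on the core, and the contact leg leading to it otherwise. By \eqref{equation:Kunneth} and Remark~\ref{remark:twisted}, \emph{the contribution of \eqref{equation:term} is negligible whenever $\sigma'$ is null.}

Let $W\to\Delta$ be a simple degeneration. Shrink $\Delta$ to a disc and extend $O$ to a section. Suppose that the classes $\alpha_j$ are defined on $W\times\BGm$. The push-forward of $\Nm(\alpha)$ to $\Delta\times BG$ is constant. Multiplying it by the class of $0\in\Delta$ and using Lemma~\ref{lemma:expansions}, we obtain
\begin{equation}
\label{equation:specialization}
\sum_\beta\langle 1;\alpha|_{W_t}\rangle_{\beta,J}=\big([\mathcal{B}/G]\to BG\big)_*\big(\theta\cdot\Nm(\alpha)\big),
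\end{equation}
where $\beta$ runs over the classes on $W_t$ with a given image in $H_2(W,\mathbb{Q})$.

\begin{proposition}
\label{proposition:smoothing}
Suppose that $(Y,D)$ is $p$-null and that $E^0(W)\to E^0(W_t)$ is surjective for all $h$. Then $W_t$ is $p$-null. The surjectivity holds if the Gysin map $E^1(D)\to E^1(Y)$ is injective, in particular if $H^{\mathrm{odd}}(D,\mathbb{Z})=0$.
\end{proposition}

\begin{proof}
Every insertion on $W_t$ extends to $W$. Tensoring the surjection with $\mathbb{Q}$ shows that $H_2(W_t,\mathbb{Q})\to H_2(W,\mathbb{Q})$ is injective, so the left side of \eqref{equation:specialization} has one term. The right side is negligible by Lemma~\ref{lemma:cutting}, because the degrees of the cores are bounded in terms of the degree of $\beta$.

The space $W\simeq W_0$ is obtained from $W_t$ by attaching the normal disc bundle of $D\subset Y$ along its circle bundle. This gives an exact sequence
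$$
E^0(W)\to E^0(W_t)\to E^1(D)\to E^1(W),
$$
and the last map followed by restriction to $Y$ is the Gysin map.
\end{proof}

\section{Birational invariance.}
\label{section:birational}

In this section we prove the following result.

\begin{theorem}
\label{theorem:birational}
A smooth projective variety birational to a $p$-null one is $p$-null. In particular, a $p$-null variety is not ruled.
\end{theorem}

Let $X$ be a smooth projective variety, and $Z\subsetneq X$ either a smooth connected subvariety or a smooth divisor. Let $\pi:Y\to X$ be the blow up of $Z$, and $D=\pi^{-1}(Z)$.

\begin{proposition}
\label{proposition:relative}
If $X$ is $p$-null, then so is $(Y,D)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theorem:birational}]
Apply Propositions~\ref{proposition:relative} and \ref{proposition:smoothing} to the degenerations of $X$ and of $Y$ to the normal cones of $Z$ and of $D$. In both, all classes extend by pull-back. So each of $X$ and $Y$ is $p$-null if and only if $(Y,D)$ is. Now use weak factorization \cite{AKMW02}. The variety $B\times\PP^1$ is not $p$-null by Lemma~\ref{lemma:fibration}.
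\end{proof}

The rest of the section is devoted to Proposition~\ref{proposition:relative}. Let $W$ be the blow up of $X\times\mathbb{A}^1$ along $Z\times 0$. Then $W_0=Y+P$, where $P$ is the projective completion of the normal bundle $\mathcal{N}$ of $Z$. The proper transform $\mathcal{Z}$ of $Z\times\mathbb{A}^1$ is disjoint from $Y$ and meets $P$ transversally in the zero section.

For a type $\sigma$ of $(Y,D)$ let $\mu_j$ be the contact orders, with $\mu_j=0$ for interior legs, and put $\mu(A)=\sum_{j\in A}\mu_j$. Let $a(\sigma)$ be the degree of $\pi_*\beta$ with respect to an ample divisor on $X$, and $\delta(\sigma)=D\cdot\beta=\mu(J)$. If $M_\sigma\neq\varnothing$, then $a(\sigma)>0$ and $\delta(\sigma)$ is bounded in terms of $a(\sigma)$. Bound $a(\sigma)$, and take $h$ so large that all types of $X$ within this bound are null. We prove that $\sigma$ is null by induction on the triple
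$$
\big(a(\sigma),\,-\delta(\sigma),\,|J|\big),
$$
ordered lexicographically. Thus a term \eqref{equation:term} is negligible if its core comes earlier than $\sigma$.

Call a curve \emph{vertical} if its image in $X$ is a point. If a core has the same value of $a$ as the whole curve, then all the other pieces are vertical. A vertical curve on $Y$ has class $k\ell$, where $k\geqslant 0$ and $\ell$ is a line in a fiber of $D\to Z$; if $Z$ is a divisor, then $k=0$. Since $D\cdot\ell=-1$, we have the following.

\begin{remark}
\label{remark:vertical}
A piece on the side of $Y$ that has a contact leg is not vertical. For a vertical rubber piece of class $k\ell$, the total contact order in the direction of $Y$ exceeds that in the direction of $P$ by $k$.
\end{remark}

\begin{lemma}
\label{lemma:boundary}
The class $\langle b;\alpha\rangle_\sigma$ is negligible if $b$ lies in the image of $\nu_*$.
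\end{lemma}

\begin{proof}
Apply Lemma~\ref{lemma:cutting}, and consider a core $\sigma'$ with $a(\sigma')=a(\sigma)$. By Remark~\ref{remark:vertical} each branch is a single rubber piece, and $\delta(\sigma')\geqslant\delta(\sigma)$. If equality holds, then $k=0$ for every branch, so every branch carries a contact leg from $J$. By stability some branch is not a trivial cylinder, and so carries at least two legs from $J$. Then $\sigma'$ has fewer legs than $\sigma$. Thus every core comes earlier than $\sigma$.
\end{proof}

It remains to treat $b=1$. We replace contact legs by conditions on jets. For $i\geqslant 1$, consider the space of morphisms $\mathrm{Spec}\,\mathbb{C}[t]/(t^i)\to W$, modulo the automorphisms of $\mathbb{C}[t]/(t^{i+1})$. Every interior leg maps to this stack, which has the same cohomology as $W\times\BGm$. The jets contained in $\mathcal{Z}$ form a smooth closed substack with the cohomology of $Z\times\BGm$. For $c\in E^0(Z\times\BGm)$ denote its push-forward by $[c]_i\in E^0(W\times\BGm)$. This class vanishes on $Y$ and on the section $O$.

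\begin{lemma}
\label{lemma:jets}
Let $N$ be the stack of vertical maps to $(P,D)$ with one interior leg and one contact leg of order $i'$. The push-forward of $[c]_i$ from $N$ to $D_{i'}$ is zero if $i'<i$. If $i'=i$, then the pull-back of $[c]_i$ to $N$ is supported on maps to the unexpanded target, and its push-forward is any prescribed class in $E^0(D_i)$ for a suitable $c$.
\end{lemma}

\begin{proof}
The pull-back of $[c]_i$ is a push-forward from the derived locus $N'\subset N$ where the jet lies in $\mathcal{Z}$. On $N'$ the interior leg is not on a constant component. Otherwise, by stability, at least two nonconstant subcurves would start from the zero section, and each would carry a contact leg. So the leg lies on a nonconstant curve in a fiber of $P\to Z$, and this curve has degree at least $i$. Hence $N'=\varnothing$ for $i'<i$.

If $i'=i$, this curve has the full degree, so stability leaves no other components. The maps in question are polynomial maps $\mathbb{A}^1\to\mathcal{N}_z$ of degree $i$, modulo scaling of the source, and $N'$ is cut out transversally by the vanishing of the first $i$ coefficients. Thus $N'$ consists of the maps $t\mapsto t^iv$ with $v\ne0$, and evaluation identifies it with $D_i$.

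In other words, $N'$ is the complement of the zero section in the bundle $\mathcal{N}\otimes\mathbb{L}^{i}$ over $Z\times\BGm$, where $\mathbb{L}$ is the cotangent line. Modulo the nilpotent ideal of reduced classes of $Z$, the Euler class of this bundle is a power of $c_1(\mathbb{L}^{i})$. The latter is a unit times a distinguished polynomial in $c_1(\mathbb{L})$. So the Euler class is not a zero divisor on $E^*(Z)[[c_1(\mathbb{L})]]$, and $E^0(Z\times\BGm)\to E^0(N')$ is surjective by the Gysin sequence.
\end{proof}

Several legs with conditions on jets may collide and produce too small a contact order. We cancel such collisions by additional insertions. Suppose that classes
$$
\tau_A\in E^0(W\times\BGm\times BG_A)
$$
are given equivariantly for all nonempty $A\subset J$. Consider maps to $W$ whose legs are interior and are indexed by the blocks of a partition of $J$, with the block $A$ carrying $\tau_A$. Take the disjoint union over all partitions. Lemma~\ref{lemma:cutting} and formula~\eqref{equation:specialization} apply without change, provided that each stack of branches is also a disjoint union over the partitions of its set of labels. Write $t_{A,i}(b)$ for the class of vertical branches in $(P,D)$ with set of labels $A$ and contact order $i$.

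We choose $\tau_A$ as follows.
\begin{itemize}
\item If $j$ is an interior leg of $\sigma$, then $\tau_{\{j\}}$ extends $\alpha_j$. An extension exists by the Mayer--Vietoris sequence, since $E^*(P)\to E^*(D)$ is surjective.
\item If $j$ is a contact leg, then $\tau_{\{j\}}=[c]_{\mu_j}$, where $c$ is such that $t_{\{j\},\mu_j}(1)=\alpha_j$.
\item If $|A|\geqslant 2$, then $\tau_A=\sum_{i<\mu(A)}[c_i]_i$, where the classes $c_i\in E^0(Z\times\BGm\times BG_A)$ are such that $t_{A,i}(1)=0$ for all $i<\mu(A)$.
\end{itemize}
The last choice is possible by induction on $|A|$ and then on $i$. Indeed, $\tau_A$ enters $t_{A,i}(1)$ only through the partition with one block, so Lemma~\ref{lemma:jets} and \eqref{equation:Kunneth} apply.

\begin{lemma}
\label{lemma:deficient}
We have $t_{A,i}(b)=0$ for all $b$ whenever $i<\mu(A)$.
\end{lemma}

\begin{proof}
We use induction on $i+|A|$. The case $b=1$ holds by construction, so let $b$ lie in the image of $\nu_*$. Apply Lemma~\ref{lemma:cutting} with the contact leg as the root. By Remark~\ref{remark:vertical} the core is the only rubber piece, and the data $(A_s,i_s)$ of the branches satisfy $\sum i_s\leqslant i$. A block on the core contributes zero unless it is a single interior label. So we may assume that $\sum\mu(A_s)=\mu(A)$, and then $i_s<\mu(A_s)$ for some $s$. The core is not a trivial cylinder, so $i_s+|A_s|<i+|A|$. Hence the term \eqref{equation:term} has a zero factor.
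\end{proof}

Now apply \eqref{equation:specialization} to the classes $\tau_A$ and the curve class $\pi_*\beta$. The class of the block containing $1$ vanishes at $O$. So the left side is negligible by Remark~\ref{remark:twisted}, because $X$ is $p$-null.

Expand the right side by Lemma~\ref{lemma:cutting}, and consider a nonzero term whose core $\sigma'$ does not come earlier than $\sigma$. Then $a(\sigma')=a(\sigma)$, so the branches are vertical maps to $(P,D)$, with some data $(A_s,i_s)$. All contact labels lie on the branches, and $i_s\geqslant\mu(A_s)$ by Lemma~\ref{lemma:deficient}. Therefore $\delta(\sigma')\geqslant\delta(\sigma)$, and equality must hold. So $i_s=\mu(A_s)$ for each $s$, and every branch carries a contact label. Then $\sigma'$ has at most $|J|$ legs, and again equality must hold.

Thus $\sigma'=\sigma$, each contact label is alone on its branch, and all interior labels lie on the core. By Lemma~\ref{lemma:jets} only unexpanded branches contribute. Over the unexpanded targets $\kappa$ is an isomorphism and $\theta=1$. Hence these terms add up to $\langle 1;\alpha\rangle_\sigma$ plus multiples of classes covered by Lemma~\ref{lemma:boundary}. So $\langle 1;\alpha\rangle_\sigma$ is negligible, which proves Proposition~\ref{proposition:relative}.

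\section{Main vanishing.}
\label{section:vanishing}

Let $S$ be a separated Deligne--Mumford stack of finite type, and $\pi:C\to S$ a family of nodal curves of genus $0$ with two disjoint sections $s_0$, $s_1$ in the smooth locus. Let $L$ be a line bundle on $C$ that is trivialized along $s_0$ and has nonnegative degree on all components of fibers. Then $\pi_*L(-s_0)$ is a vector bundle. Below, degree means the degree of $L$.

In a fiber, the \emph{path} is the chain of components joining $s_0$ to $s_1$. A \emph{side branch} is a subcurve cut off by a node and containing neither section, and a \emph{tail} is an irreducible side branch. A component is \emph{first} if it has positive degree and all components separating it from $s_0$ have degree zero. The stabilizer of the point of $S$ acts on each component $C'$ of the path through a group of rotations; denote its order by $w(C')$. For other components put $w(C')=1$.

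We call the family \emph{admissible} if in each fiber the path has positive degree, and every first component $C'$ has degree at least $p\,w(C')$.

\begin{theorem}
\label{theorem:Euler}
For an admissible family the class $\mathrm{e}(\pi_*L(-s_0))$ is negligible for all sufficiently large $h$.
\end{theorem}

We always contract components of degree zero with at most two special points, which does not change the bundle.

\begin{remark}
\label{remark:admissible}
Admissibility is preserved if a set of tails invariant under the stabilizer is deleted. It is also preserved if such a set is \emph{collapsed}, which means that the degree of each tail is transferred to its neighbor. Indeed, if the neighbor $C'$ becomes first in this way, then the tail was first, and its orbit contains at least $w(C')$ tails attached to $C'$.
\end{remark}

\begin{lemma}
\label{lemma:chains}
Theorem~\ref{theorem:Euler} holds if there are no side branches.
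\end{lemma}

\begin{proof}
A family of two-pointed chains has a canonical action of $\mathbb{G}_m$ by rotations. Linearize $L$ with weight zero at $s_0$. Then $\pi_*L(-s_0)$ is the sum of its weight line bundles $L_1,\ldots,L_m$, where $m=\deg L$. Let $\mathbb{L}$ be the cotangent line at $s_0$. We have $L_j\cong\mathbb{L}^{j}$ wherever the first component has degree at least $j$.

Let $U_i\subset S$ be the open set where the first component has degree at least $p^{i+1}$ and the stabilizer acts on $\mathbb{L}^{p^i}$ through a group of order prime to $p$. By admissibility finitely many $U_i$ cover $S$. On $U_i$ some power of $\mathbb{L}^{p^i}$ with exponent prime to $p$ descends to the coarse space, so $c_1(\mathbb{L}^{p^i})^{\dim S+1}=0$. Hence $c_1(L_{p^{i+1}})$ is negligible on $U_i$ when $p^h>\dim S$. A product of classes vanishing on the respective members of an open cover is zero, and this product divides the Euler class.
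\end{proof}

\begin{lemma}
\label{lemma:difference}
Let $\varphi:F\to F'$ be a map of bundles of equal rank on $S$ that is invertible outside a closed substack $S_0$, and has constant rank along $S_0$, with image $F''$. If $\mathrm{e}(F'')$ is negligible on $S_0$, then $\mathrm{e}(F')-\mathrm{e}(F)$ is negligible.
\end{lemma}

\begin{proof}
The difference has a natural lift to cohomology with supports in $S_0$, because in the universal case a lift supported on the degeneracy locus exists and is unique. Near $S_0$ the map $\varphi$ is topologically the direct sum of the identity of $F''$ and another map, so this lift is a multiple of $\mathrm{e}(F'')$. Now use excision, with a neighborhood that retracts onto $S_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:Euler}]
We use induction on $m=\deg L$. For a given $m$ we assume that all side branches have degree at least $k$, and use descending induction on $k$. The case $k\geqslant m$ is Lemma~\ref{lemma:chains}, and we need the case $k=1$.

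Let $\mathfrak{M}$ be the smooth Artin stack of all $(C,s_0,s_1,L)$ of degree $m$ whose side branches have degree at least $k$. The side branches of degree exactly $k$ are tails, and they define a divisor with normal crossings in $\mathfrak{M}$. Collapsing them gives a family $(C',L')$ with no side branches of degree $k$ or less. Locally $C$ is the blow up of $C'$ along disjoint centers $(u_i,a_i)$, where $a_i$ is the smoothing parameter of the $i$-th tail and $u_i$ is a coordinate on the fibers of $C'$. We have
\begin{equation}
\label{equation:ideal}
\pi_*L(-s_0)=\pi'_*\Big(L'(-s_0)\otimes\prod_i(u_i,a_i)^k\Big).
\end{equation}

We order the tails as in \cite{Zho22}. Blow up the strata of the above divisor successively, starting with the deepest one. This gives $\widetilde{\mathfrak{M}}\to\mathfrak{M}$ with smooth divisors $\Delta_1,\ldots,\Delta_s$ crossing normally. Along $\Delta_j$ a set $I_j$ of $j$ tails is distinguished. If $b_j$ is a local equation of $\Delta_j$, then $a_i$ is, up to a unit, the product of those $b_j$ for which $i\in I_j$.

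The push-forward of $1$ to $\mathfrak{M}$ equals $1$ at a general point, so it is a unit. By base change and the projection formula, the pull-back from $S$ to $S\times_{\mathfrak{M}}\widetilde{\mathfrak{M}}$ is injective in $K$-cohomology. Thus we may assume that $S$ maps to $\widetilde{\mathfrak{M}}$.

Let $a_{i,l}$ be obtained from $a_i$ by dropping the factors $b_1,\ldots,b_l$, and define $F_l$ by the right side of \eqref{equation:ideal} with $a_{i,l}$ in place of $a_i$. This is the bundle attached to the family obtained by blowing up the centers $(u_i,a_{i,l})$. We get maps
$$
\pi_*L(-s_0)=F_0\to F_1\to\cdots\to F_s=\pi'_*L'(-s_0),
$$
and $F_{l-1}\to F_l$ is invertible outside $\Delta_l$.

For $i\in I_l$ the generator $a_{i,l-1}^ju_i^{k-j}$ goes to $b_l^j$ times the generator $a_{i,l}^ju_i^{k-j}$. Along $\Delta_l$ only $j=0$ survives. So there our map first restricts sections to the curve with the tails of $I_l$ deleted, which is surjective, and then multiplies them by the $u_i^k$, which is injective. Its image is therefore the bundle attached to a family of degree $m-lk$. Over $S$ this family is admissible by Remark~\ref{remark:admissible}.

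By induction on $m$ and Lemma~\ref{lemma:difference}, each $\mathrm{e}(F_l)-\mathrm{e}(F_{l-1})$ is negligible on $S$. The class $\mathrm{e}(F_s)$ is negligible by induction on $k$. Only finitely many families occur in this argument, and they do not depend on $h$.
\end{proof}

\begin{proposition}
\label{proposition:hypersurfaces}
Let $m\geqslant3$ be odd, and $e>p$ be prime to $p$.
\begin{itemize}
\item A smooth hypersurface $\Phi\subset\PP^{m+1}$ of degree $e$ is $p$-null.
\item Let $q>p$ be prime to $pe$, and $f$ a nonsingular form of degree $e$ in $x_1,\ldots,x_m$. Let $\Phi$ be the hypersurface
$$
f(x_1,\ldots,x_m)+z^q+t^{qe}=0
$$
in the weighted projective stack $\PP(q^m,e,1)$, and $D\subset\Phi$ the divisor $t=0$. Then $(\Phi,D)$ is $p$-null.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\PP$ be the ambient space, with the boundary $t=0$ in the second case, and $L=\cO_\PP(\Phi)$. First we show that every insertion comes from $\PP$.

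The orders of stabilizers and the degree of $\Phi$ are prime to $p$. By the Lefschetz theorem and Poincar\'e duality, $H^*(\Phi,\mathbb{Z}_{(p)})$ has no torsion, and its even part is generated by $c_1(\cO(1))$. This is where we use that $m$ is odd. Hence $E^0(\Phi)$ is generated by $c_1(\cO(1))$, which settles interior legs.

In the second case the coarse space of $D$ is $\PP^{m-1}$, with coordinates $x_i$, because $q$ and $e$ are coprime. Nontrivial stabilizers of $D$ have order $q$ and occur along the hypersurface $\{f=0\}\subset\PP^{m-1}$, which has odd dimension $m-2$. So every sector is a gerbe of roots of $\cO(1)$ over $D$ or over this hypersurface. In either case $E^0$ of the base is generated by $c_1(\cO(1))$. By the Gysin sequence, as in Lemma~\ref{lemma:jets}, $E^0$ of the sector is generated by the Chern class of the root. This class extends to the corresponding sector of $\PP$.

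The bundle $L$ is the pull-back of an ample bundle on the coarse space $|\PP|$. The stack $M_\sigma$ is the derived zero locus of a section of $\pi_*L(-s_0)$ on the corresponding stack of maps to $\PP$. So our invariant is the push-forward of
$$
\mathrm{e}\big(\pi_*L(-s_0)\big)\cdot b\cdot\ev^*\Nm(\alpha)
$$
from the latter stack. The bundle is pulled back from the stack of ordinary two-pointed stable maps to $|\PP|$, with legs $0$ and $1$, such that $\ev_0=O$. Let $S$ be the open part of that stack where $\ev_1\neq O$. It depends only on the degree, and not on $J$ or $\rho$.

The family over $S$ is admissible. Indeed, the path is nonconstant. A first component $C'$ passes through $O$, so one of the affine coordinates at $O$ is nonconstant on it. In the second case these coordinates are $x_i/t^q$ and $z/t^e$. Such a function is invariant under the rotations of $C'$, and its $e$-th or $q$-th power is a ratio of sections of $L$. Hence $\deg L|_{C'}\geqslant p\,w(C')$.

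By Theorem~\ref{theorem:Euler} the Euler class is negligible over $S$ for large $h$. If $1$ is a contact leg, then always $\ev_1\ne O$. If it is interior, then $\ev_1^*\alpha_1$ vanishes on a neighborhood of the locus $\ev_1=O$. In both cases the product is negligible.
\end{proof}

\section{Nonruledness.}
\label{section:nonruledness}

In this section we prove the theorems of Section~\ref{section:introduction}. Propositions~\ref{proposition:relative} and \ref{proposition:smoothing} give the following.

\begin{corollary}
\label{corollary:component}
Let $W$ be a simple degeneration that is a scheme. If a connected component of $Y$ is $p$-null and $H^{\mathrm{odd}}(D,\mathbb{Z})=0$, then $W_t$ is $p$-null.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{theorem:smoothing}]
Let $p<e$ be a prime not dividing $e$, for instance a divisor of $e-1$. Make a base change ramified to order $e$ at the singular fiber, and blow up its singular points. Near this fiber we obtain a simple degeneration. The components of $Y$ are smooth hypersurfaces of degree $e$ in $\PP^{n+1}$. The components of $D$ are smooth hypersurfaces of even dimension $n-1$, which have no odd cohomology. So the smooth fibers are $p$-null by Proposition~\ref{proposition:hypersurfaces} and Corollary~\ref{corollary:component}. All their deformations are then $p$-null, and Theorem~\ref{theorem:birational} applies.
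\end{proof}

Let $X\in|dH|$ be a smooth divisor of dimension $n\geqslant3$. Any two such divisors are deformation equivalent.

\begin{lemma}
\label{lemma:odd}
Suppose that $n$ is odd, $p<e\leqslant d$ and $p\nmid e$. Then $X$ is $p$-null.
\end{lemma}

\begin{proof}
Take $n+1$ general sections of $H$. They vanish transversally on a nonempty finite set. A general form of degree $e$ in these sections, with coefficients in $H^0((d-e)H)$, defines a divisor with ordinary points of multiplicity $e$ on this set and no other singularities. Join it to a general member of $|dH|$ by a pencil, and apply the previous proof.
\end{proof}

In even dimension we replace the singular points by a singular curve of positive genus. Its transversal singularity is chosen so that every even class, including those of middle degree, extends over the degeneration.

\begin{lemma}
\label{lemma:even}
Suppose that $n$ is even. Let $q,e>p$ be coprime numbers such that $p\nmid qe$ and $q\mid d$. Suppose that either $d\geqslant 2e$, or $d\geqslant\max(e,3q)$. Then $X$ is $p$-null.
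\end{lemma}

\begin{proof}
Put $m=n-1$, and let $V\to\PP^{n+1}$ be a finite morphism given by sections of $H$. Let $x_1,\ldots,x_m,z$ be the pull-backs of general forms, where $z$ has degree $d/q$. If $d\geqslant 2e$, take two of the $x_i$ quadratic and the others linear. Otherwise take all of them linear. In both cases these forms define a smooth curve of positive genus in $\PP^{n+1}$. Hence they vanish transversally along a smooth curve $\Lambda\subset V$ with no rational components.

Let $\mathcal{V}$ be the stack-theoretic weighted blow up of $V\times\mathbb{A}^1$ along $\Lambda\times 0$, where $x_i$, $z$ and the coordinate $t$ have weights $q$, $e$ and $1$. Thus
$$
x_i=u^qx_i',\qquad z=u^ez',\qquad t=ut',
$$
where $u$ is the equation of the exceptional divisor $\Pi$, and $x'_i$, $z'$, $t'$ have no common zeros. The stack $\mathcal{V}$ is smooth, and $\Pi$ is a $\PP(q^m,e,1)$-bundle over $\Lambda$. Let $W\subset\mathcal{V}$ be given by
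$$
f(x_1',\ldots,x_m')+z'^{\,q}+g\,t'^{\,qe}=0,
$$
where $g\in H^0(dH)$ is general, and $f$ is a general form of degree $e$ whose coefficients are sections of the multiples of $H$ that make the total degree $d$. These multiples are nonnegative, so $W$ is a general member of a free linear system. By Bertini's theorem it is a simple degeneration near $t=0$, with $Y=W\cap\Pi$ and $W_t\in|dH|$.

Choose $O$ in a general fiber $\Phi$ of $Y\to\Lambda$. A map from a curve of genus $0$ to $\Lambda$ is constant, and has neither deformations nor obstructions once the image of one point is fixed. So the derived stacks of maps to $(Y,D)$ through $O$ are those of $(\Phi,D\cap\Phi)$. Hence $(Y,D)$ is $p$-null by Proposition~\ref{proposition:hypersurfaces}.

By Proposition~\ref{proposition:smoothing} it remains to show that the Gysin map $E^1(D)\to E^1(Y)$ is injective. The divisor $D\subset\Pi$ is given by $t'=f+z'^{\,q}=0$. As the coefficient of $z'^{\,q}$ vanishes nowhere, the coarse space of $D$ is a $\PP^{m-1}$-bundle over $\Lambda$. All stabilizers have order prime to $p$. So if $\zeta=c_1(\cO(1))$, then $E^*(D)$ and $E^*(\Pi)$ are free over $E^*(\Lambda)$, with bases $1,\ldots,\zeta^{m-1}$ and $1,\ldots,\zeta^{m+1}$. Modulo the nilpotent ideal of reduced classes of $\Lambda$, the Gysin map $E^*(D)\to E^*(\Pi)$ sends $\zeta^i$ to a unit times $\zeta^{i+2}$. So it is split injective, and it factors through $E^*(Y)$.
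\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
If $n$ is odd, use Lemma~\ref{lemma:odd} with $p=2$ and $e=3$. If $n$ is even, then $d\geqslant 9$ is divisible by $3$, by $4$, or by a prime $\ell\geqslant5$. Accordingly, use Lemma~\ref{lemma:even} with
$$
(q,e,p)=(3,5,2),\qquad(4,5,3),\qquad(\ell,3,2).
$$
Here $d\geqslant 2e$ unless $d=9$, in which case $d=3q$. Now apply Theorem~\ref{theorem:birational}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:fibrations}]
Suppose that $X$ has such a fibration. By \cite{BCHM10} it is birational to a Mori fiber space of relative dimension at most $k$. The geometric generic fiber is a terminal Fano variety, so it belongs to a bounded family by \cite{Bi21}.

Take the functorial resolution of the generic fiber. After stratifying the bounded family, we see that a combination of the anticanonical class and of the exceptional divisors of the successive blow ups, with bounded coefficients, is an ample line bundle. It is defined over the function field of the base. Thus $X$ has a smooth projective model as in Lemma~\ref{lemma:fibration}, with a bounded family depending only on $k$. By Theorem~\ref{theorem:birational} there is a number $p(k)$ such that $X$ is not $p$-null for any $p>p(k)$.

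The number $d$ has at most $\log_2d$ prime divisors. So for large $d$ there are primes $p$ and $e$ not dividing $d$ with $p(k)<p<e\leqslant d/2$. Then $X$ is $p$-null by Lemma~\ref{lemma:odd}, or by Lemma~\ref{lemma:even} with $q=d$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{lemma:double-space}
A smooth double cover of $\PP^n$ branched over a quartic is $2$-null for odd $n\geqslant3$.
\end{lemma}

\begin{proof}
Let $f_i$ be general forms of degree $i$, and consider the family
$$
w^2=f_2^2-4f_1f_3+t^2f_4.
$$
Near $t=0$ both the total space and the central fiber are singular exactly along the smooth complete intersection $\Sigma=\{w=f_1=f_2=f_3=t=0\}$. Blow up $\Sigma$. Since $f_4$ cuts out a smooth divisor on $\Sigma$, possibly empty, we get a simple degeneration.

Let $Y$ be the proper transform of the central fiber. It is birational to the smooth cubic $y^2f_1+yf_2+f_3=0$ in $\PP^{n+1}$. So it is $2$-null by Proposition~\ref{proposition:hypersurfaces} and Theorem~\ref{theorem:birational}. The divisor $D$ is the split quadric surface bundle $(w-f_2)(w+f_2)+4f_1f_3=0$ over $\Sigma$. The dimension $n-3$ of $\Sigma$ is even, so $H^{\mathrm{odd}}(D,\mathbb{Z})=0$. Apply Corollary~\ref{corollary:component}.
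\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:double}]
Put $n=\dim(V)$ and take general sections $x_1,\ldots,x_n$ of $H$. Blow up the finite set $x_1=\cdots=x_n=t=0$ in $V\times\mathbb{A}^1$, and let $\Pi$ be the exceptional divisor. Quartic forms in $x_1,\ldots,x_n,t$ with coefficients in $H^0((2r-4)H)$ give a free linear subsystem of $|2(rH-2\Pi)|$. Near $t=0$, the double cover branched over its general member is a simple degeneration. Its smooth fibers are double covers of $V$ branched over divisors in $|2rH|$, and all of those with smooth branch divisor are deformation equivalent.

Let $Y$ be the preimage of $\Pi$. Its components are $2$-null by Lemma~\ref{lemma:double-space}. The components of $D$ are smooth double spaces of even dimension, which have no odd cohomology. So the smooth fibers are $2$-null by Corollary~\ref{corollary:component}, and Theorem~\ref{theorem:birational} finishes the proof.
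\end{proof}

\begin{thebibliography}{AKMW02}

\bibitem[AB21]{AB21} M.\,Abouzaid, A.\,Blumberg, \emph{Arnold conjecture and Morava $K$-theory}, arXiv:2103.01507.

\bibitem[AMS24]{AMS24} M.\,Abouzaid, M.\,McLean, I.\,Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, Geom. Funct. Anal. \textbf{34} (2024).

\bibitem[ACFW13]{ACFW13} D.\,Abramovich, C.\,Cadman, B.\,Fantechi, J.\,Wise, \emph{Expanded degenerations and pairs}, Comm. Algebra \textbf{41} (2013).

\bibitem[AF16]{AF16} D.\,Abramovich, B.\,Fantechi, \emph{Orbifold techniques in degeneration formulas}, Ann. Sc. Norm. Super. Pisa \textbf{16} (2016).

\bibitem[AKMW02]{AKMW02} D.\,Abramovich, K.\,Karu, K.\,Matsuki, J.\,W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem[An95]{An95} M.\,Ando, \emph{Isogenies of formal group laws and power operations in the cohomology theories $E_n$}, Duke Math. J. \textbf{79} (1995).

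\bibitem[BX22]{BX22} S.\,Bai, G.\,Xu, \emph{An integral Euler cycle in normally complex orbifolds and $\mathbb{Z}$-valued Gromov--Witten type invariants}, arXiv:2201.02688.

\bibitem[Bi21]{Bi21} C.\,Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[BCHM10]{BCHM10} C.\,Birkar, P.\,Cascini, C.\,Hacon, J.\,McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BBPZ26]{BBPZ26} C.\,B\"ohning, H.-C.\,Graf von Bothmer, A.\,Pirutka, Z.\,Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[Ch06]{Ch06} I.\,Cheltsov, \emph{Double cubics and double quartics}, Math. Z. \textbf{253} (2006).

\bibitem[CG72]{CG72} H.\,Clemens, P.\,Griffiths, \emph{The intermediate Jacobian of the cubic threefold}, Ann. of Math. \textbf{95} (1972).

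\bibitem[dF13]{dF13} T.\,de Fernex, \emph{Birationally rigid hypersurfaces}, Invent. Math. \textbf{192} (2013); erratum, \textbf{203} (2016).

\bibitem[Fi26]{Fi26} E.\,Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem[Ho26]{Ho26} J.\,Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[HS96]{HS96} M.\,Hovey, H.\,Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. \textbf{124} (1996).

\bibitem[HLR08]{HLR08} J.\,Hu, T.-J.\,Li, Y.\,Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. \textbf{172} (2008).

\bibitem[KKPY25]{KKPY25} L.\,Katzarkov, M.\,Kontsevich, T.\,Pantev, T.\,Y.\,Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Kh19]{Kh19} A.\,Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

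\bibitem[Ko96]{Ko96} J.\,Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Ko19]{Ko19} J.\,Koll\'ar, \emph{The rigidity theorem of Fano--Segre--Iskovskikh--Manin--Pukhlikov--Corti--Cheltsov--de Fernex--Ein--Musta\c{t}\u{a}--Zhuang}, in Birational geometry of hypersurfaces, Springer, 2019.

\bibitem[Li02]{Li02} J.\,Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. \textbf{60} (2002).

\bibitem[MP06]{MP06} D.\,Maulik, R.\,Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology \textbf{45} (2006).

\bibitem[Pu16]{Pu16} A.\,Pukhlikov, \emph{Birational geometry of Fano hypersurfaces of index two}, Math. Ann. \textbf{366} (2016).

\bibitem[Sch19]{Sch19} S.\,Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem[St98]{St98} N.\,Strickland, \emph{Morava $E$-theory of symmetric groups}, Topology \textbf{37} (1998).

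\bibitem[TZ26]{TZ26} Yu.\,Tschinkel, Z.\,Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Zho22]{Zho22} Y.\,Zhou, \emph{Quasimap wall-crossing for GIT quotients}, Invent. Math. \textbf{227} (2022).

\bibitem[Zhu20]{Zhu20} Y.\,Zhu, \emph{Norm coherence for descent of level structures on formal deformations}, J. Pure Appl. Algebra \textbf{224} (2020).

\bibitem[Zh20]{Zh20} Z.\,Zhuang, \emph{Birational superrigidity and $K$-stability of Fano complete intersections of index one}, Duke Math. J. \textbf{169} (2020).

\end{thebibliography}

\end{document}
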